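\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title[Square-root cancellation in character sums of the resultant]{Free products, quantum shuffle algebras, and square-root cancellation in character sums of the resultant}
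\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove near square-root cancellation over $\F_q[t]$, in all variables at once, for products of M\"obius functions and characters of resultants of prime-power order. For characters of $2$-power order we allow Gauss sums in place of M\"obius functions, and we continue the generating series meromorphically almost to the square-root barrier. This gives an asymptotic expansion, with error $O((2+\delta)^nq^{n/2})$ and explicit leading terms, for the sum of normalized Gauss sums of order $2^k$ over primes of degree $n$. The topological input is a vanishing theorem of slope one for a perverse sheaf on the space of coprime polynomials, whose cohomology we compute from a free product of quantum divided power algebras.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $f$ and $g$ be monic polynomials with roots $a_1,\dots,a_n$ and $b_1,\dots,b_m$. Their \emph{resultant} and the \emph{discriminant} of $f$ are
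\[ \cR(f,g)=\prod_{i,j}(a_i-b_j),\qquad \disc f=\prod_{i<j}(a_i-a_j)^2. \]
Fix a finite field $\F_q$ of odd order. Sums and products below run over monic polynomials in $\F_q[t]$ unless stated otherwise, $P$ denotes a prime, and $|f|=q^{\deg f}$. Every character of $\F_q^\times$, including the trivial one, is extended by zero, and $\eps$ is the quadratic character. For a character $\chi$, the function $\chi(\cR(f,g))$ is a power residue symbol.

In response to a question of Ellenberg and Shusterman, Hoang \cite{Hoa23} used the homology of mixed braid groups to bound the sum of $\chi(\cR(f,g))$ over square-free $f,g$ of degrees $n,m$. His bound saves about $q^{\max(n,m)/2}$, which is square-root cancellation in one of the two variables. The purpose of this paper is to study sums of this kind down to the square root of the total number of terms.

For $d\in\N^r$ we write $|d|=\sum d_i$. Our first result concerns sums with no main term.

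\begin{thm}\label{thm:A}
Let $\chi_{ij}$, for $1\le i<j\le r$, be characters of $\F_q^\times$ whose orders are powers of a single prime. Then for $d\in\N^r$ and $n=|d|$,
\[ \Bigg|\sum_{\deg f_i=d_i}\ \prod_i\mu(f_i)\prod_{i<j}\chi_{ij}(\cR(f_i,f_j))\Bigg|\le\frac{n!}{d_1!\cdots d_r!}\,q^{(n+J_r(n))/2}. \]
Here $J_r(n)=O_r(n/\log n)$ is the largest number of distinct Lyndon words in $r$ letters with total length at most $n$.
\end{thm}

The sum has $q^n$ terms, and the bound is at most $r^nq^{n/2+o(n)}$.

With other weights in place of $\mu$, main terms appear. Put
\[ \gamma_\chi(f)=(\chi\eps)(\disc f). \]
Then $\gamma_\eps=\mu^2$, and $\gamma_1(f)=(-1)^{\deg f}\mu(f)$ by Pellet's formula. In general $\gamma_\chi$ is a normalized Gauss sum. Fix a nontrivial additive character $e$ of $\F_q$, let $\tau(\chi)=\sum_b\chi(b)e(b)$, and let
\[ G_\chi(g,f)=\sum_{b\bmod f}\chi\Big(\prod_{f(a)=0}b(a)\Big)\,e\big(\mathrm{res}(gb/f)\big), \]
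where roots are counted with multiplicity and $\mathrm{res}$ is the coefficient of $t^{-1}$ at infinity. If $\chi(-1)=\eps(-1)=1$, the Hasse--Davenport relation gives
\begin{equation}\label{eq:HD}
G_\chi(1,f)=\tau(\chi)^{\deg f}\gamma_\chi(f)
\end{equation}
(see \cite[\S2]{Saw24}). For $\chi$ of order $h>1$ we set $\kappa(\chi)=(\sqrt q/\tau(\chi))^h$, a number of modulus one.

A \emph{system of characters} of rank $r$ consists of characters $\chi_i$ for $1\le i\le r$ and $\chi_{ij}=\chi_{ji}$ for $i\ne j$. To it we attach
\[ a(f_1,\dots,f_r)=\prod_i\gamma_{\chi_i}(f_i)\prod_{i<j}\chi_{ij}(\cR(f_i,f_j)),\qquad
Z(x)=\sum_{f_1,\dots,f_r}\frac{a(f_1,\dots,f_r)}{|f_1\cdots f_r|^{1/2}}\prod_ix_i^{\deg f_i}. \]
The series converges trivially for $|x_i|<q^{-1/2}$, and square-root cancellation corresponds to the polydisc $|x_i|<1$. We call the system \emph{admissible} if $q\equiv1\pmod4$, all its characters have $2$-power order and are trivial on $-1$, and $\chi_{ij}$ lies in the group $\langle\chi_i,\eps\rangle$ for all $i\neq j$. Let $n_i$ be the order of that group. When $q\equiv1\pmod4$, this covers every product of Jacobi symbols with weights $\mu^2$ or $\mu$, and in particular the sum of Ellenberg and Shusterman.

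\begin{thm}\label{thm:B}
For an admissible system, $Z(x)$ continues meromorphically to the domain $|x_1|+\dots+|x_r|<1$. Its poles lie on hypersurfaces $qw(x)=1$, where $w$ is a nonempty product of the monomials $\kappa(\psi)x_i^{n_i}$, with $1\le i\le r$ and $\psi\in\{\chi_i,\chi_i\eps\}$ nontrivial.
\end{thm}

Our main application is to the bias of Gauss sums at primes.

\begin{thm}\label{thm:C}
Let $N\ge4$ be a power of $2$, let $q\equiv1\pmod{2N}$, and let $\chi$ have order $N$. Put $\theta=(\tau(\chi)/\tau(\chi\eps))^N$. Let $\Lambda$ be the finite set of $\lambda\in\C$ such that $|\lambda|>2$ and $\lambda^{kN}=q\theta^b$ for some integers $k\ge1$ and $0\le b\le k$. There are polynomials $p_\lambda$ such that for every $\delta>0$,
\[ \sum_{\deg P=n}\frac{G_\chi(1,P)}{|P|^{1/2}}=\frac{q^{n/2}}{n}\sum_{\lambda\in\Lambda}p_\lambda(n)\lambda^n+O_{q,\delta}\big((2+\delta)^nq^{n/2}\big). \]
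If $q>2^N$, the terms with $k=1$ are given by
\[ \sum_{|\lambda|=q^{1/N}}p_\lambda(n)\lambda^n=
\begin{cases}
q^m(1-\theta^m)&\text{if }n=Nm,\\
\tau(\chi)\,q^m(1+\theta^m)&\text{if }n=Nm+1,\\
0&\text{otherwise.}
\end{cases} \]
\end{thm}

In terms of $X=q^n$, the possible terms have size $X^{1/2+1/(kN)}$ up to powers of $\log X$, and the error has exponent $\frac12+\log_q(2+\delta)$. The three theorems are proved in Section~\ref{sec:sums}.

Patterson \cite{Pat78} predicted a bias of order $X^{5/6}/\log X$ for cubic Gauss sums over the Eisenstein primes. Dunn and Radziwi\l\l{} \cite{DR24} proved a smoothed form under GRH, and an unconditional proof is given in the preprint \cite{OAI26}. The quartic analogue is conjectured in \cite{DDHL23}. Over $\F_q[t]$, Ma \cite{Ma26a} proved the upper bound $O_q(4^nX^{1/2+1/N})$ for prime powers $N$ and conjectured that the exponent is sharp. Since $|1-\theta^m|^2+|1+\theta^m|^2=4$, Theorem~\ref{thm:C} shows that it is sharp in the cases covered, and it goes on to describe the lower-order terms.

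This work belongs to the program, begun by Ellenberg--Venkatesh--Westerland \cite{EVW16} and Ellenberg--Tran--Westerland \cite{ETW17}, of estimating arithmetic sums through the homology of braid groups. Homological stability gives a main term and a power saving \cite{BDPW23,MPPRW24,LL25}, and homological vanishing gives a power saving \cite{ES26}. Ma \cite{Ma26a,Ma26b} showed how to approximate the optimal slopes by finite computations, and obtained near square-root cancellation for almost all twisting characters. In Theorem~\ref{thm:A} the order may be as small as $2$. Randal-Williams \cite{RW25} proved higher-order stability theorems with slopes tending to one for $E_2$-algebras in positive characteristic. On the analytic side, $Z(x)$ is the square-free part of one of Sawin's multiple Dirichlet series \cite{Saw24}. Sawin and Whitehead \cite{SW25} continue such series by functional equations when the associated Weyl groupoid is finite. Theorem~\ref{thm:B} has no such finiteness hypothesis.

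Our results have two limitations. We do not obtain Theorems~\ref{thm:B} and~\ref{thm:C} for characters of odd order (see Remark~\ref{rem:odd}). Also, the Betti numbers cost a factor $r^n$, so the exponents approach $\frac12$ only as $q$ grows.

\subsection{Outline of the argument}

The function $a$ is the trace function of a rank-one local system $\cL_d$ on the space of configurations of $d_i$ points of color $i$, for $1\le i\le r$. Its cohomology can contain infinite families of classes far from the middle degree, and these produce main terms. We remove them by changing the boundary condition. Let $\cP_d$ be the perverse sheaf obtained by extending $\cL_d$ by derived direct image across collisions of equal colors, and then by zero across collisions of different colors. Our main topological result is the following.

\begin{thm}\label{thm:top_intro}
If all the characters of the system have order a power of one prime, then $\dim H^j_c(\cP_d)$ is at most the number of $j$-element sets of Lyndon words with total content $d$. In particular $H^j_c(\cP_d)=0$ for $j>J_r(|d|)$.
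\end{thm}

This is proved as Theorem~\ref{thm:top}. Under the equivalence of Kapranov and Schechtman \cite{KS20}, the sheaves $\cP_d$ correspond to a free product of quantum divided power algebras. In Section~\ref{sec:alg} we show that the dual of this free product becomes a reduced commutative Hopf algebra modulo a prime, and hence a polynomial ring by Borel's theorem. This step is modeled on the polynomiality of the ring of quasi-symmetric functions \cite{Haz01,BR08}.

For M\"obius weights $\cP_d$ is just the extension by zero, and Theorem~\ref{thm:A} follows. For admissible systems, Section~\ref{sec:euler} computes the trace function of $\cP_d$ and bounds the Frobenius weights on its cohomology. In Section~\ref{sec:sums} we introduce infinitely many auxiliary colors, chosen so that the series attached to the sheaves $\cP_d$ is $Z(x)$ times an ordinary Euler product. The poles of $Z$ then lie among the zeros of that product.

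\section{Free products of quantum divided power algebras}\label{sec:alg}

In this section we bound the homology of two graded algebras by reducing them modulo a prime.

\subsection{Lyndon words}

A \emph{Lyndon word} is a nonempty word that is strictly smaller than all its other rotations. The \emph{content} $c(u)\in\N^r$ of a word $u$ records how often each letter occurs. Every word is uniquely a nonincreasing product of Lyndon words \cite{Reu93}, so
\begin{equation}\label{eq:lyndon}
\frac1{1-x_1-\dots-x_r}=\prod_{u\text{ Lyndon}}\frac1{1-x^{c(u)}}.
\end{equation}
Let $L(j,d)$ be the number of $j$-element sets of Lyndon words whose contents add up to $d$. By \eqref{eq:lyndon},
\begin{equation}\label{eq:multinomial}
\sum_jL(j,d)\le\frac{|d|!}{d_1!\cdots d_r!}.
\end{equation}

\begin{lem}\label{lem:words}
Give the letters of an alphabet positive integer degrees, with finitely many letters of each degree. For each $\delta>0$ there is $C$ such that any set of words of total degree $n$ has at most $\delta n+C$ elements. Moreover $J_r(n)=O_r(n/\log n)$.
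\end{lem}

\begin{proof}
At most $n/M$ of the words have degree at least $M$, and only finitely many words have degree less than $M$. For $r\ge2$ letters of degree one and an integer $M$, the latter number is at most $r^M$. Take $M=\lceil\frac12\log_rn\rceil$. For $r=1$ there is only one Lyndon word.
\end{proof}

\subsection{The free product and its dual}

Let $R$ be a commutative ring and $(q_{ij})$ an $r\times r$ matrix of units of $R$. We braid $\Z^r$-graded $R$-modules by
\[ y\otimes z\mapsto\prod_{i,j}q_{ij}^{d_id'_j}\,z\otimes y,\qquad \deg y=d,\ \deg z=d'. \]
The \emph{quantum divided power algebra} $\Gamma_i$ is the quantum shuffle algebra on one generator whose degree is the $i$-th basis vector. It has basis $y_i^{(n)}$ for $n\ge0$, with
\[ y_i^{(m)}y_i^{(n)}=\binom{m+n}{m}_{q_{ii}}y_i^{(m+n)},\qquad \Delta y_i^{(n)}=\sum_{m=0}^ny_i^{(m)}\otimes y_i^{(n-m)}. \]

\begin{defn}
Let $U_R=\Gamma_1*\dots*\Gamma_r$ be the free product of these algebras. Let $\Delta$ be the algebra map from $U_R$ to its braided tensor square that extends the coproducts of the $\Gamma_i$. We denote by $\mathfrak Q_R$ the graded dual of $U_R$, with the product dual to $\Delta$.
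\end{defn}

Coassociativity can be checked on generators, so $U_R$ is a braided bialgebra. It has a basis consisting of the products
\begin{equation}\label{eq:basis}
y_{i_1}^{(m_1)}\cdots y_{i_k}^{(m_k)},\qquad m_1,\dots,m_k>0,\quad i_1\ne i_2,\ \dots,\ i_{k-1}\ne i_k.
\end{equation}
These correspond to words in $r$ letters. Hence $\mathfrak Q_R$ is free over $R$ with Hilbert series \eqref{eq:lyndon}, and its formation commutes with change of ring.

Recall Borel's theorem \cite[Theorem 7.11]{MM65}: a connected commutative graded Hopf algebra of finite type over $\F_\ell$ is, as an algebra, a tensor product of algebras $\F_\ell[z]$ and $\F_\ell[z]/(z^{\ell^k})$. We use commutativity without signs, which amounts to doubling all degrees.

\begin{prop}\label{prop:Q}
Let $\ell$ be prime, and suppose that all $q_{ij}\in\C$ are roots of unity of $\ell$-power order. Then
\[ \dim\Tor^{\mathfrak Q_\C}_j(\C,\C)_d\le L(j,d). \]
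\end{prop}

\begin{proof}
Choose a root of unity $\zeta\ne1$ of $\ell$-power order such that every $q_{ij}$ is a power of $\zeta$. Let $R$ be the localization of $\Z[\zeta]$ at $(1-\zeta)$. It is a discrete valuation ring with residue field $\F_\ell$, in which every $q_{ij}$ becomes $1$. The degree-$d$ part of the normalized bar complex of $\mathfrak Q_R$ is a bounded complex of finite free $R$-modules. Its Betti numbers over $\C$ are at most those over $\F_\ell$, so it is enough to treat $\mathfrak Q=\mathfrak Q_{\F_\ell}$.

Over $\F_\ell$ the braiding is trivial. Thus $U_{\F_\ell}$ is an ordinary cocommutative Hopf algebra, and $\mathfrak Q$ is commutative. The series $g_i(s)=\sum_ny_i^{(n)}s^n$ are group-like, and so are their products. Therefore, for each sequence $i_1,\dots,i_k$, the map
\[ \mathfrak Q\longrightarrow\F_\ell[s_1,\dots,s_k],\qquad z\longmapsto\langle z,\,g_{i_1}(s_1)\cdots g_{i_k}(s_k)\rangle \]
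is a ring homomorphism. (These are the commutative analogues of Feigin's homomorphisms.) The coefficients of these polynomials include the values of $z$ on the basis \eqref{eq:basis}, so the maps are jointly injective. It follows that $\mathfrak Q$ is reduced.

By Borel's theorem $\mathfrak Q$ is a polynomial ring. Any homogeneous lift of a basis of the indecomposables is a system of polynomial generators, so we may take the generators homogeneous for the $\Z^r$-grading. By \eqref{eq:lyndon}, the number of generators of degree $d$ is the number of Lyndon words of content $d$. The Koszul resolution identifies $\Tor_j^{\mathfrak Q}(\F_\ell,\F_\ell)$ with the $j$-th exterior power of the space of generators. In degree $d$ this has dimension $L(j,d)$.
\end{proof}

\subsection{The quantum shuffle algebra}

Let $V$ have a basis of $r$ vectors whose degrees are the basis vectors of $\Z^r$. Let $\mathfrak A(V)$ be its quantum shuffle algebra. The next bound is a form of F.~Cohen's computation \cite{Coh76} of the mod $2$ homology of colored configuration spaces.

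\begin{prop}\label{prop:shuffle}
If all $q_{ij}\in\C$ are roots of unity of $2$-power order, then coefficientwise
\[ \sum_{j,d}\dim\Tor_j^{\mathfrak A(V)}(\C,\C)_d\,x^d\le\prod_{k\ge0}\frac1{1-x_1^{2^k}-\dots-x_r^{2^k}}. \]
\end{prop}

\begin{proof}
As above, we may replace $\mathfrak A(V)$ by the ordinary shuffle algebra over $\F_2$. There every element of positive degree has square zero. By Borel's theorem the algebra is a tensor product of algebras $\F_2[z]/(z^2)$, and we may choose the generators $z$ to be $\Z^r$-homogeneous. Comparing Hilbert series gives $\prod_z(1+x^{\deg z})=(1-\sum x_i)^{-1}$. The series of total dimensions of $\Tor$ is
\[ \prod_z\frac{1}{1-x^{\deg z}}=\prod_{k\ge0}\prod_z\big(1+x^{2^k\deg z}\big), \]
which is the stated product.
\end{proof}

\section{Cohomology of spaces of coprime polynomials}\label{sec:top}

In this section we define the sheaves $\cP_d$ and compute their cohomology from the algebra $\mathfrak Q$. Fix a system of characters whose orders are powers of a prime $\ell\nmid q$, and an isomorphism $\overline{\mathbb Q}_\ell\cong\C$. Cohomology of varieties over $\F_q$ is taken over $\overline\F_q$.

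\subsection{The sheaves}

For $d\in\N^r$ and $n=|d|$, let $X_d=\prod_i\A^{d_i}$ be the space of tuples of monic polynomials of degrees $d_i$. There are affine open immersions
\[ C_d\xrightarrow{\ v\ }Y_d\xrightarrow{\ u\ }X_d, \]
where $Y_d$ consists of the pairwise coprime tuples and $C_d$ of those which are also square-free. Let $\cL_d$ be the rank-one local system on $C_d$ with trace function $a$. It is the tensor product of the Kummer sheaves of $\chi_i\eps$ and $\chi_{ij}$, pulled back along the discriminants and resultants.

\begin{defn}
We set $\cP_d=u_!Rv_*\cL_d[n](n/2)$, a perverse sheaf on $X_d$.
\end{defn}

The resultants are invertible on $Y_d$. By the K\"unneth and projection formulas, $Rv_*\cL_d$ is therefore obtained from the external product of the corresponding one-color complexes, by restricting to $Y_d$ and tensoring with the Kummer sheaves of the resultants.

\begin{lem}\label{lem:clean}
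If every $\chi_i$ is trivial, then $Rv_*\cL_d=v_!\cL_d$.
\end{lem}

\begin{proof}
By the preceding remark we may assume $r=1$. Then $\cL_n$ is the sign local system. Push the constant sheaf forward along the quotient map $\A^n\to\A^n/S_n=X_n$ and take the sign-isotypic summand. Its stalk vanishes at a polynomial with a repeated root, so it is $v_!\cL_n$. This summand is Verdier self-dual up to shift and twist, so it is also $Rv_*\cL_n$.
\end{proof}

We call this summand the \emph{M\"obius sheaf}. It is pure of weight zero and perverse after a shift by $n$. For $n\ge2$ it has no compactly supported cohomology, since $S_n$ acts trivially on $H_c^*(\A^n)$.

The spaces and Kummer sheaves above are defined over $S=\operatorname{Spec}\Z[\zeta,1/2\ell]$, for a root of unity $\zeta$ of order twice a power of $\ell$. So they have complex counterparts.

\begin{lem}\label{lem:compare}
The dimensions of $H^j_c(X_d,\cP_d)$ and $H^j_c(C_d,\cL_d)$ are the same over $\overline\F_q$ and over $\C$.
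\end{lem}

\begin{proof}
Let $\tilde C\subset\tilde Y\subset\A^n$ be obtained from $C_d\subset Y_d$ by ordering the roots. The groups in question are the $\prod_iS_{d_i}$-invariants of the analogous groups for $\tilde Y$ and $\tilde C$.

Let $\overline C$ be the fiber of the Fulton--MacPherson space $\mathbb P^1[n+1]$ \cite{FM94} on which the last point is $\infty$. It is a smooth projective compactification of $\tilde C$ over $S$. Its boundary has relative normal crossings, with a component for each subset of $\{1,\dots,n,\infty\}$ having at least two elements. Remove the components whose subset contains $\infty$ or two different colors. The remaining open set $W$ is the preimage of $\tilde Y$ under $\overline C\to(\mathbb P^1)^n$, so it is proper over $\tilde Y$.

The group for $\tilde Y$ is thus the cohomology of $\overline C$ with coefficients in the complex obtained from $\cL_d$ by derived direct image to $W$, followed by extension by zero. \'Etale locally, this complex is an external product of constant sheaves and of $!$- or $*$-extensions of Kummer sheaves from $\mathbb G_m$ to $\A^1$. So its formation commutes with base change, and it is locally acyclic over $S$. Its cohomology sheaves on $S$ are then lisse, as are their invariants. The same argument with $W=\tilde C$ treats $H^j_c(C_d,\cL_d)$.
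\end{proof}

\subsection{A vanishing theorem}

We use the following theorem of Kapranov and Schechtman \cite[\S3.3]{KS20}, in the braided category $\mathcal V$ of finite-dimensional $\Z^r$-graded vector spaces from Section~\ref{sec:alg}.

\begin{thm}[\cite{KS20}]\label{thm:KS}
Graded bialgebras $H=\bigoplus_{n\ge0}H_n$ in $\mathcal V$ with $H_0=\C$ are equivalent to factorizable systems $(\mathcal F_n)$ of $\mathcal V$-valued perverse sheaves on the spaces $\Sym^n(\C)$, constructible for the diagonal stratification. Under this equivalence:
\begin{enumerate}
\item the stalk of $\mathcal F_n$ at $t^n$ has cohomology $\Tor^H_j(\C,\C)_n$ in degree $-j$;
\item graded duality corresponds to Verdier duality;
\item the tensor algebra and the quantum shuffle algebra of $V$ correspond to the $!$-extension and the $*$-extension, respectively, of the local systems $V^{\otimes n}\otimes\mathrm{sgn}$ on the square-free loci, placed in degree $-n$.
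\end{enumerate}
\end{thm}

Scaling contracts $\Sym^n(\C)$ to $t^n$ and preserves the stratification, so the stalk in (1) is also the global cohomology. Together with (2), this gives
\begin{equation}\label{eq:Hc}
\dim H^j_c(\Sym^n(\C),\mathcal F_n)_d=\dim\Tor_j^{H^*}(\C,\C)_d .
\end{equation}

\begin{thm}\label{thm:top}
We have $\dim H^j_c(X_d,\cP_d)\le L(j,d)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:compare} we may work over $\C$. Let $\zeta(\psi)$ be the monodromy of the Kummer sheaf of a character $\psi$. It is a root of unity of the same order as $\psi$, it is multiplicative in $\psi$, and $\zeta(\eps)=-1$. The half twist of two points of color $i$ acts on $\cL_d$ by $-\zeta(\chi_i)$. The full twist of points of colors $i\ne j$ acts by $\zeta(\chi_{ij})$, as in \cite[\S5]{Hoa23}. Put
\[ q_{ii}=\zeta(\chi_i),\qquad q_{ij}=\zeta(\chi_{ij}),\quad q_{ji}=1\qquad(i<j). \]
These all have $\ell$-power order. The direct image of $\bigoplus_{|d|=n}\cL_d$ on the uncolored configuration space is $V^{\otimes n}\otimes\mathrm{sgn}$.

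Let $\mathcal F_n$ be the direct image of $\bigoplus_{|d|=n}\cP_d$ under the finite maps $X_d\to\Sym^n(\C)$ that forget colors. These sheaves form a factorizable system. Indeed, over the divisors supported in a union of disjoint discs, each of $X_d$, $Y_d$ and $C_d$ is a disjoint union of products of the corresponding spaces for the separate discs. By the K\"unneth formula, the factorization isomorphisms of the $\cL_d$ extend to the $\cP_d$. A morphism between two complexes of the form $u_!Rv_*(-)$ is determined by its restriction to $C_d$, so the extensions satisfy the required compatibilities.

Let $H$ be the corresponding bialgebra. Let $H_{(i)}$ be the sub-bialgebra in the degrees that involve only the color $i$. In these degrees $\cP_d$ is the $*$-extension, so $H_{(i)}=\Gamma_i$ by Theorem~\ref{thm:KS}(3). We obtain a map of bialgebras $\phi:U_\C\to H$.

We claim that $\phi$ induces an isomorphism on $\Tor(\C,\C)$. If $d$ involves one color, the two bar complexes agree in degree $d$. If $d$ involves several colors, then $\Tor^{U_\C}$ vanishes in degree $d$, because the positive-degree $\Tor$ of a free product is the direct sum of those of its factors. So does $\Tor^H$, by Theorem~\ref{thm:KS}(1): the only point of $X_d$ above $t^n$ lies outside $Y_d$. This proves the claim.

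A map of connected graded algebras that is an isomorphism on $\Tor_1$ and $\Tor_2$ is an isomorphism. Hence $H^*\cong\mathfrak Q_\C$, and the theorem follows from \eqref{eq:Hc} and Proposition~\ref{prop:Q}.
\end{proof}

The proof over $\C$ applies to any roots of unity of $\ell$-power order. With Lemma~\ref{lem:clean} and Poincar\'e duality it gives the following statement about mixed braid groups.

\begin{cor}
Let $\rho$ be a character of $B_d=\pi_1(C_d(\C))$. Suppose that $\rho$ is $-1$ on half twists of strands of the same color, and has $\ell$-power order on full twists of strands of different colors. Then $H_i(B_d;\rho)=0$ for $i<|d|-J_r(|d|)$.
\end{cor}

We will also need a bound for the cohomology of $\cL_d$ itself. Apply \eqref{eq:Hc} to the tensor algebra, whose dual is a quantum shuffle algebra, as in \cite{ETW17}. Proposition~\ref{prop:shuffle} and Lemma~\ref{lem:compare} then give:

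\begin{cor}\label{cor:betti}
If $\ell=2$, the series $\sum_d\dim H^*_c(C_d,\cL_d)\,x^d$ converges absolutely for $\sum|x_i|<1$.
\end{cor}

\section{Euler products and Frobenius weights}\label{sec:euler}

Throughout this section the system is admissible. We compute the trace function of $\cP_d$ and use it to bound weights. An argument is needed for the latter, since $Rv_*$ raises weights.

Over $\F_{q^k}$ the same sheaves give the system obtained by composing with the norm, which is again admissible. Every nontrivial character $\psi$ that occurs has even order, so by Hasse--Davenport $\kappa(\psi)$ is replaced by $\kappa(\psi)^k$. The identities below therefore hold compatibly over all finite extensions of $\F_q$. Recall that the trace functions over all these extensions determine the class of a complex in the Grothendieck group \cite[Th\'eor\`eme 1.1.2]{Lau87}.

\subsection{The trace function}

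Let $\mathbf R=\Z[\C^\times]$, with basis $[\alpha]$. Let $\tr_k:\mathbf R\to\C$ be the ring map $[\alpha]\mapsto\alpha^k$. The maps $\tr_k$, for $k\ge1$, are jointly injective. A \emph{monomial} is an element $w=[\alpha]x^\beta$ of $\mathbf R[[x_1,\dots,x_r]]$. Its \emph{degree} is $|\beta|$ and its \emph{size} is $|\alpha|$.

We use formal Dirichlet series in symbols $\langle f\rangle$, where $f=(f_1,\dots,f_r)$ and the symbols multiply componentwise. We write $|f|=|f_1\cdots f_r|$. For a prime $P$, the rule
\[ w(P)=\alpha^{\deg P}\big\langle(P^{\beta_1},\dots,P^{\beta_r})\big\rangle \]
extends to a ring map $F\mapsto F(P)$ on $\mathbf R[[x_1,\dots,x_r]]$. If $\chi_i$ is trivial put $E_i=1$, and if it has order $h>1$ put
\begin{equation}\label{eq:Ei}
E_i=\frac{1-[\kappa(\chi_i)]x_i^h}{1-[\kappa(\chi_i)/q]x_i^h}.
\end{equation}
Let $a^*$ be the trace function of $u_!Rv_*\cL_d$.

\begin{lem}\label{lem:rank1}
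If $r=1$, then
\[ \sum_f\frac{a^*(f)}{|f|^{1/2}}\langle f\rangle=\sum_f\frac{a(f)}{|f|^{1/2}}\langle f\rangle\cdot\prod_PE_1(P). \]
\end{lem}

\begin{proof}
For trivial $\chi=\chi_1$ this is Lemma~\ref{lem:clean}. Suppose $\chi$ has order $h>1$, and let $K_n=v_{!*}(\cL_n[n])[-n]$. By \cite{Saw24}, the trace function of $K_n$ is the coefficient of the rank-one axiomatic Dirichlet series. That coefficient is computed in \cite[\S\S1.3, 2]{SW25}. In view of \eqref{eq:HD}, it equals
\[ \sum_{f=gb^h}\gamma_\chi(g)\,c(\chi)^{\deg b},\qquad c(\chi)=q^{h-1}\tau(\chi)^{-h}. \]
Thus, in the Grothendieck group,
\[ [K_n]=\sum_{m}\big[\pi_{m*}\big(v_!\cL_{n-hm}\boxtimes\mathcal C_m\big)\big]. \]
Here $\pi_m$ is the finite map $(g,b)\mapsto gb^h$ with $\deg b=m$, and $\mathcal C_m$ is the geometrically constant rank-one sheaf on $\A^m$ with Frobenius eigenvalue $c(\chi)^m$.

Apply Verdier duality, followed by $[-2n](-n)$, to the same identity for $\overline\chi$. The left side becomes $[K_n]$ for $\chi$. On the right, $v_!$ becomes $Rv_*$, all shifts are even, and the eigenvalue becomes
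\[ \big(q^{h-1}/c(\overline\chi)\big)^m=\tau(\overline\chi)^{hm}=(qc(\chi))^m. \]
Consequently
\[ \sum_{f=gb^h}a(g)\,c(\chi)^{\deg b}=\sum_{f=gb^h}a^*(g)\,(qc(\chi))^{\deg b}. \]
Since $q^{-h/2}\cdot qc(\chi)=\kappa(\chi)$, this is the stated identity.
\end{proof}

For general $r$, define
\begin{equation}\label{eq:E}
E=1+\sum_i(E_i-1).
\end{equation}

\begin{prop}\label{prop:trace}
We have
\[ \sum_f\frac{a^*(f)}{|f|^{1/2}}\langle f\rangle=\Bigg(\sum_g\frac{a(g)}{|g|^{1/2}}\langle g\rangle\prod_i\prod_{P\mid g_i}\frac{E_i}{E}(P)\Bigg)\prod_PE(P). \]
\end{prop}

\begin{proof}
The function $a^*(f)$ is the product of the one-color functions of Lemma~\ref{lem:rank1} and of $\prod_{i<j}\chi_{ij}(\cR(f_i,f_j))$. Expand each one-color function as a sum over $f_i=g_ib_i^{n_i}$, with $g_i$ square-free and with $b_i=1$ when $\chi_i$ is trivial. By admissibility $\chi_{ij}^{n_i}=1$. So $\chi_{ij}(\cR(f_i,f_j))$ equals $\chi_{ij}(\cR(g_i,g_j))$ if $f_i$ and $f_j$ are coprime, and it is zero otherwise.

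Now fix $g$ and sum over the $b_i$, one prime at a time. A prime dividing $g_i$ may divide $b_i$ but no other $b_j$, so it contributes $E_i(P)$. Any other prime may divide at most one of the $b_j$, so it contributes $E(P)$.
\end{proof}

\subsection{Weights}

Every series in $\mathbf R[[x_1,\dots,x_r]]$ with constant term $1$ can be factored, by induction on degree, as
\begin{equation}\label{eq:factor}
\prod_w(1-w)^{b_w},\qquad b_w\in\Z.
\end{equation}
Here $w$ runs over monomials of positive degree, finitely many in each degree, and each $w$ is a product of monomials occurring in the series.

\begin{prop}\label{prop:weights}
Every Frobenius eigenvalue on $H^j_c(X_d,\cP_d)$ has modulus at most $q^j$.
\end{prop}

\begin{proof}
We realize the two factors in Proposition~\ref{prop:trace} by perverse sheaves. Note that all the monomials in $E$ and in $E_i/E$ have size at most $1$.

For the first factor, write $E_i/E$ as a sum of signed monomials $\pm w$, with repetitions. Expanding the product over $P\mid g_i$ amounts to factoring $g_i=\prod_wg_{i,w}$. A monomial $w=[\alpha]x^\beta$ then contributes $\alpha^{\deg g_{i,w}}$, times $\mu(g_{i,w})$ if its sign is negative. Fix the degrees of all the $g_{i,w}$, with sum $m$. Up to a global sign, the resulting function is the trace function of a rank-one local system on the square-free coprime locus in $\A^m$. This local system has weight at most $-m$, because of the factor $|g|^{-1/2}$. Shift it by $m$, extend it by zero, and push it forward along the finite map that records the Dirichlet symbol. The result is a perverse sheaf $\mathcal A$ of weights at most $0$ on some $X_{d'}$.

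For the second factor, use \eqref{eq:factor} for $E$. If $w=[\alpha]x^\beta$, then $\prod_P(1-w(P))^{-1}$ and $\prod_P(1-w(P))$ are sums over a polynomial $b$ of the symbol $\langle(b^{\beta_i})_i\rangle$, with coefficients $\alpha^{\deg b}$ and $\alpha^{\deg b}\mu(b)$ respectively. For $\deg b=m$ they come, up to sign, from the constant sheaf or the M\"obius sheaf on $\A^m$, twisted by $\alpha^m$ and shifted by $m$. These perverse sheaves are pure. Their compactly supported cohomology is either zero, or lies in degree $m$ and has weight at most $2m$. Taking external products and finite direct images, we see that the second factor is an integer combination of pure perverse sheaves $\mathcal E$ for which $H_c^j(\mathcal E)$ has weights at most $2j$.

Write $*$ for the external product followed by direct image along the finite multiplication map. It is exact on perverse sheaves and preserves purity. We have shown that $[\cP_d]$ is a finite integer combination of classes $[\mathcal A*\mathcal E]$. The simple perverse sheaves form a basis of the Grothendieck group. So every simple constituent $\mathcal S$ of $\cP_d$ is a constituent of some $\mathcal S'*\mathcal E$, with $\mathcal S'$ a simple constituent of some $\mathcal A$.

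Now $\mathcal S'$ is pure of weight at most $0$, and $\mathcal S'*\mathcal E$ is pure, hence geometrically semisimple \cite[\S5.3]{BBD82}. It follows that $H^j_c(\mathcal S)$ is a Frobenius-stable subquotient of
\[ H^j_c(\mathcal S'*\mathcal E)=\bigoplus_{j_1+j_2=j}H^{j_1}_c(\mathcal S')\otimes H^{j_2}_c(\mathcal E). \]
By Artin's vanishing theorem only $j_1\ge0$ occurs. By Deligne's theorem the weights are at most $j_1+2j_2\le2j$. The long exact sequences for a composition series of $\cP_d$ complete the proof.
\end{proof}

\section{Character sums of the resultant}\label{sec:sums}

In this section we prove the three arithmetic theorems of the introduction.

\subsection{M\"obius weights}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take all $\chi_i$ trivial, and take $\ell=2$ if the $\chi_{ij}$ are trivial too. Up to sign, the sum is $\sum a(f)$ over $X_d(\F_q)$. By Lemma~\ref{lem:clean}, $\cP_d$ is the extension by zero of $\cL_d[n](n/2)$. By Deligne's theorem, the eigenvalues on $H^j_c(X_d,\cP_d)$ have modulus at most $q^{j/2}$. The trace formula and Theorem~\ref{thm:top} bound the sum by
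\[ q^{n/2}\sum_jL(j,d)\,q^{j/2}. \]
Now apply \eqref{eq:multinomial} and Lemma~\ref{lem:words}.
\end{proof}

\subsection{Meromorphic continuation}\label{subsec:mero}

Fix an admissible system. We will cancel the factors $E_i/E$ in Proposition~\ref{prop:trace} by adding colors. We use the identities
\begin{equation}\label{eq:mult}
\gamma_\chi(fg)=\gamma_\chi(f)\gamma_\chi(g)\chi^2(\cR(f,g)),\qquad(-1)^{\deg f}\gamma_{\chi\eps}(f)=\mu(f)\gamma_\chi(f).
\end{equation}

Let $\mathcal W$ be the monoid generated by $[1/q]$ and by the monomials $[\kappa(\psi)]x_i^{n_i}$ of Theorem~\ref{thm:B}. An \emph{auxiliary color} $\nu$ consists of a type $i\in\{1,\dots,r\}$, a sign $s_\nu$, and a monomial $m_\nu\in x_i\mathcal W$. Its character $\chi_\nu$ is $\chi_i$ if $s_\nu=1$, and $\chi_i\eps$ if $s_\nu=-1$. For colors $\nu,\nu'$ of types $i,j$, we set $\chi_{\nu\nu'}=\chi_{ij}$ if $i\ne j$, and $\chi_{\nu\nu'}=\chi_i^2$ if $i=j$. Every finite family of auxiliary colors is then an admissible system.

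Let $E_\nu$ be the series \eqref{eq:Ei} for $\chi_\nu$, with $m_\nu$ substituted for the variable. For a family with finitely many colors of each degree $\deg m_\nu$, put $E=1+\sum_\nu(E_\nu-1)$. All monomials in these series lie in $\mathcal W$.

\begin{lem}\label{lem:colors}
There is a family of auxiliary colors, finite in each degree and with repetitions allowed, such that for each $i$
\[ \sum_{\nu\text{ of type }i}s_\nu m_\nu E_\nu=x_iE. \]
Its colors of degree one are $x_1,\dots,x_r$, with positive sign.
\end{lem}

\begin{proof}
Rewrite the equation as
\[ \sum_{\nu\text{ of type }i}s_\nu m_\nu=x_iE-\sum_{\nu\text{ of type }i}s_\nu m_\nu(E_\nu-1). \]
The series $E_\nu-1$ has no terms of degree less than $2\deg m_\nu$. So the degree-$n$ part of the right side involves only colors of degree less than $n$. It is a finite signed sum of monomials in $x_i\mathcal W$, and we take these as the colors of type $i$ and degree $n$.
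\end{proof}

Fix such a family, and factor $E=\prod_w(1-w)^{b_w}$ as in \eqref{eq:factor}, with $w\in\mathcal W$. For a Frobenius module $H$, let $[H]\in\mathbf R$ be the sum of $[\alpha]$ over its eigenvalues. Define two series in $\mathbf R[[x_1,\dots,x_r]]$ by
\begin{align*}
\mathbf Z&=\sum_d\sum_j(-1)^j\big[H^j_c(C_d,\cL_d)(|d|/2)\big]\,x^d,\\
\mathbf Z^*&=\sum_{d'}\sum_j(-1)^{j+|d'|}\big[H^j_c(X_{d'},\cP_{d'})\big]\prod_\nu(s_\nu m_\nu)^{d'_\nu}.
\end{align*}
The first refers to the original system, and $\tr_1\mathbf Z=Z$. In the second, $d'$ runs over finitely supported degree vectors for the auxiliary colors.

\begin{prop}\label{prop:identity}
We have $\displaystyle\mathbf Z^*=\mathbf Z\cdot\prod_w(1-[q]w)^{b_w}$.
\end{prop}

\begin{proof}
It is enough to check this after applying each $\tr_k$. The computation for $\tr_k$ is the one for $\tr_1$ carried out over $\F_{q^k}$, so we take $k=1$. For $F\in\mathbf R[[x_1,\dots,x_r]]$, write $F_P$ for the result of replacing each $[\alpha]x^\beta$ by $(\alpha x^\beta)^{\deg P}$.

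Only finitely many colors contribute in each degree. So we may apply Proposition~\ref{prop:trace} to the auxiliary system, and substitute $\prod_\nu(s_\nu\tr_1m_\nu)^{\deg f_\nu}$ for $\langle f\rangle$. By the trace formula, the left side becomes $\tr_1\mathbf Z^*$. The exponent in \eqref{eq:Ei} is even, so the signs $s_\nu$ do not affect the Euler factors. These become $E_{\nu,P}$ and $E_P$.

In the first factor on the right, group the tuples $(g_\nu)$ according to the products $f_i=\prod_{\nu\text{ of type }i}g_\nu$. By \eqref{eq:mult}, that factor is
\[ \sum_{f_1,\dots,f_r}\frac{a(f)}{|f|^{1/2}}\prod_i\prod_{P\mid f_i}\Bigg(\sum_{\nu\text{ of type }i}\frac{s_\nu m_\nu E_\nu}{E}\Bigg)_P. \]
By Lemma~\ref{lem:colors} the innermost expression is $x_i^{\deg P}$, so the sum is $Z(x)$. The second factor is $\prod_PE_P$. It equals $\prod_w(1-q\tr_1w)^{b_w}$, because $\prod_P(1-z^{\deg P})=1-qz$.
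\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Fix $\delta>0$. Call a series in $\mathbf R[[x_1,\dots,x_r]]$ \emph{small} if there is $C$ such that its monomials of degree $n$ have size at most $Cq^{\delta n}$. The small series form a ring.

The series $\mathbf Z^*$ is small. Indeed, suppose $H^j_c(X_{d'},\cP_{d'})\ne0$ contributes in degree $n$. By Theorem~\ref{thm:top} there are $j$ distinct words in the auxiliary colors with total degree $n$. So $j\le\delta n+O(1)$ by Lemma~\ref{lem:words}. The claim follows from Proposition~\ref{prop:weights}, as the $m_\nu$ have size at most $1$.

Let $\mathbf D$ be the finite product of $(1-[q]w)^{b_w}$ over those $w$ with size $1$, degree less than $1/\delta$, and $b_w>0$. By Proposition~\ref{prop:identity}, $\mathbf D\mathbf Z$ is $\mathbf Z^*$ times the product of $(1-[q]w)^{-b_w}$ over the remaining $w$. Those of size $1$ and degree less than $1/\delta$ contribute a polynomial. Each of the others has size at most $1/q$ or degree at least $1/\delta$. For these, $[q]w$ has size at most $q^{\delta\deg w}$, and this property is preserved under products. Hence $\mathbf D\mathbf Z$ is small.

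Finally we count monomials. The coefficient of $x^d$ in $\mathbf Z$ is a signed sum of $\dim H^*_c(C_d,\cL_d)$ elements $[\alpha]$, and $\mathbf D$ is a polynomial. By smallness and Corollary~\ref{cor:betti}, the series $\tr_1(\mathbf D)\,Z$ converges absolutely for $q^\delta\sum|x_i|<1$. The elements of $\mathcal W$ of size $1$ and positive degree are the products named in the theorem. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{rem}\label{rem:odd}
The negative signs in Lemma~\ref{lem:colors} force us to use $\chi_i\eps$ along with $\chi_i$, and so does the detection of primes below. If $\chi_i$ has odd order greater than one, then $\chi_i\eps$ does not have prime-power order, and Theorem~\ref{thm:top} does not apply. This is why Theorems~\ref{thm:B} and~\ref{thm:C} are restricted to powers of $2$.
\end{rem}

\subsection{Gauss sums over primes}

Let $N$, $q$ and $\chi$ be as in Theorem~\ref{thm:C}, and write $\kappa_+=\kappa(\chi)$ and $\kappa_-=\kappa(\chi\eps)$. Then $\theta=\kappa_-/\kappa_+$. To evaluate the leading terms we need the series
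\[ \Psi_f(x)=\sum_{f\mid F}\frac{\gamma_\chi(F)}{|F|^{1/2}}x^{\deg F}\qquad(f\text{ square-free}). \]
For $r=1$, Theorem~\ref{thm:top} shows that $\cP_n$ has no compactly supported cohomology when $n\ge2$. So Lemma~\ref{lem:rank1} recovers the known formula
\begin{equation}\label{eq:Psi1}
\Psi_1(x)=(1+\sqrt q\,x)\,\frac{1-\kappa_+x^N}{1-q\kappa_+x^N}.
\end{equation}

We use two standard facts about Kubota's Dirichlet series \cite{KP84,Hof92,Pat07}; see also \cite{DFL25}. First, for monic $g$,
\[ (1-q^{N+1}z^N)\sum_FG_\chi(g,F)z^{\deg F} \]
is a polynomial in $z$. Second, by the periodicity theorem, its values at the zeros of $1-q^{N+1}z^N$ do not change when $g$ is multiplied by an $N$-th power. The following is a familiar consequence.

\begin{lem}\label{lem:typeI}
The function $(1-q\kappa_+x^N)\Psi_f(x)$ is holomorphic for $|x|<1$. At a point $x_0$ with $q\kappa_+x_0^N=1$, its value is
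\[ (1+\sqrt q\,x_0)(1-q^{-1})\prod_{P\mid f}\frac1{|P|+1}. \]
\end{lem}

\begin{proof}
For $P\mid f$, the sum $G_\chi(f^N,P^k)$ equals $1$ for $k=0$, equals $|P|^N-|P|^{N-1}$ for $k=N$, and equals $|P|^NG_\chi(1,P)$ for $k=N+1$. It vanishes for all other $k$. For $F$ prime to $f$ we have $G_\chi(f^N,F)=G_\chi(1,F)$. Put $z=x/(\tau(\chi)\sqrt q)$ and $z_P=(\kappa_+x^N)^{\deg P}$. Then $q^{N+1}z^N=q\kappa_+x^N$. Twisted multiplicativity and \eqref{eq:HD} give
\[ \sum_FG_\chi(f^N,F)z^{\deg F}=\sum_F\frac{\gamma_\chi(F)}{|F|^{1/2}}x^{\deg F}\prod_{P\mid f}\omega_P(F), \]
where
\[ \omega_P(F)=1+\Big(1-\frac1{|P|}\Big)z_P-\Big(1-\frac{z_P}{|P|}\Big)\mathbf 1_{P\mid F}. \]
The right side is a combination of the $\Psi_{f'}$ with $f'\mid f$, and the coefficient of $\Psi_f$ does not vanish for $|x|<1$. Induction on $f$ proves the first assertion.

Let $\mathbb E$ be the linear functional that sends the function $\mathbf 1_{f\mid F}$ to the value of $(1-q\kappa_+x^N)\Psi_f$ at $x_0$. Periodicity says that $\mathbb E\big[\prod_{P\mid f}\omega_P\big]=\mathbb E[1]$ for all $f$. Hence $\mathbb E\big[\prod_{P\mid f}(\omega_P-1)\big]=0$ for $f\ne1$. At $x_0$ we have $z_P=1/|P|$, so
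\[ \omega_P-1=-\Big(1-\frac1{|P|^2}\Big)\Big(\mathbf 1_{P\mid F}-\frac1{|P|+1}\Big). \]
It follows that $\mathbb E[\mathbf 1_{f\mid F}]=\mathbb E[1]\prod_{P\mid f}(|P|+1)^{-1}$. The value $\mathbb E[1]$ is given by \eqref{eq:Psi1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The system $\chi_1=\chi$, $\chi_2=\chi\eps$, $\chi_{12}=\chi^2$ is admissible, with $n_1=n_2=N$. By \eqref{eq:mult},
\[ T(x,y):=Z(x,-y)=\sum_F\frac{\gamma_\chi(F)}{|F|^{1/2}}\prod_{P\mid F}\big(x^{\deg P}-y^{\deg P}\big). \]
In particular $T(x,x)=1$, and only primes contribute to the first derivatives along the diagonal:
\[ \Phi(x):=\tfrac12\big(x\partial_x-y\partial_y\big)T\,\Big|_{y=x}=\sum_P\deg P\,\frac{\gamma_\chi(P)}{|P|^{1/2}}x^{\deg P}. \]
By Theorem~\ref{thm:B}, $\Phi$ is meromorphic for $|x|<\frac12$. Each pole $x_0$ satisfies $q\kappa_+^{k-b}\kappa_-^bx_0^{kN}=1$ for some $k\ge1$ and $0\le b\le k$. Thus $\lambda=\tau(\chi)/(\sqrt q\,x_0)$ satisfies $\lambda^{kN}=q\theta^b$, and it lies in $\Lambda$. By Cauchy's theorem, the $n$-th coefficient of $\Phi$ is a sum of polynomials in $n$ times the $x_0^{-n}$, plus $O((2+\delta)^n)$. Multiplying by $(\tau(\chi)/\sqrt q)^nq^{n/2}/n$ and using \eqref{eq:HD} gives the expansion.

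Now suppose $q>2^N$, and let $|x_0|=q^{-1/N}$. Put $A(x)=1-q\kappa_+x^N$ and $B(y)=1-q\kappa_-y^N$. By the last sentence of Lemma~\ref{lem:colors}, the monomials of size $1$ and degree $N$ in the factorization of $E$ are $[\kappa_+]x_1^N$ and $[\kappa_-]x_2^N$, each with $b_w=1$. All other factors of $\mathbf D$ have degree at least $2N$, and they do not vanish at $(x_0,-x_0)$. So $H=ABT$ is holomorphic near $(x_0,x_0)$.

Suppose $A(x_0)=0$. We have $T=\sum_f\mu(f)(y/x)^{\deg f}\Psi_f(x)$. Applying Lemma~\ref{lem:typeI} to each coefficient in $y$, we find
\[ R_+(y):=(AT)(x_0,y)=(1+\sqrt q\,x_0)(1-q^{-1})\prod_P\Big(1-\frac{(y/x_0)^{\deg P}}{|P|+1}\Big) \]
for small $y$. The identity persists under meromorphic continuation. Since $\prod_P(1-z^{\deg P}/|P|)=1-z$, the Euler product is $1-y/x_0$ times a function that is holomorphic for $|y/x_0|<q$. At $y=x_0$ that function equals $\prod_P(1-|P|^{-2})^{-1}=(1-q^{-1})^{-1}$. Therefore
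\[ R_+(y)=(1+\sqrt q\,x_0)(1-y/x_0)+O\big((y-x_0)^2\big). \]
By \eqref{eq:mult}, $T$ is unchanged when $(\chi,x,y)$ is replaced by $(\chi\eps,-y,-x)$. So if $B(x_0)=0$, then in the same way
\[ R_-(x):=(BT)(x,x_0)=(1-\sqrt q\,x_0)(1-x/x_0)+O\big((x-x_0)^2\big). \]

Set $R_+=0$ if $A(x_0)\ne0$, and $R_-=0$ if $B(x_0)\ne0$. We claim that
\[ T-\frac{R_+(y)}{A(x)}-\frac{R_-(x)}{B(y)} \]
is holomorphic near $(x_0,x_0)$. This is clear unless $A$ and $B$ both vanish at $x_0$. In that case $H(x_0,y)=R_+(y)B(y)$ and $H(x,x_0)=R_-(x)A(x)$. So $H(x_0,x_0)=0$, and $H-H(x_0,y)-H(x,x_0)$ is divisible by $A(x)B(y)$. This proves the claim.

Apply $\frac12(x\partial_x-y\partial_y)$ and restrict to the diagonal. Near a zero $x_0$ of $A$ we have $A(x)=N(1-x/x_0)+O((x-x_0)^2)$, and likewise for $B$. We conclude that
\[ \Phi(x)-\frac{1+\sqrt q\,x}{1-q\kappa_+x^N}+\frac{1-\sqrt q\,x}{1-q\kappa_-x^N} \]
has no poles on the circle $|x|=q^{-1/N}$. So the poles on this circle contribute $q^m(\kappa_+^m-\kappa_-^m)$ to the coefficient of $x^{Nm}$, and $q^{m+1/2}(\kappa_+^m+\kappa_-^m)$ to the coefficient of $x^{Nm+1}$. They contribute nothing to the other coefficients. Multiplying by $(\tau(\chi)/\sqrt q)^n$, and using $(\tau(\chi)/\sqrt q)^N=\kappa_+^{-1}$, gives the stated formula.
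\end{proof}

\end{document}
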